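\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Corollary}[Theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{Definition}[Theorem]{Definition}
\newtheorem{Remarks}[Theorem]{Remarks}
\numberwithin{equation}{section}

\newcommand{\Pic}{\operatorname{Pic}}
\renewcommand{\O}{{\mathcal O}}
\newcommand{\I}{{\mathcal I}}
\newcommand{\N}{{\mathcal N}}
\renewcommand{\L}{{\mathcal L}}
\newcommand{\A}{{\mathcal A}}
\newcommand{\B}{{\mathcal B}}
\newcommand{\E}{{\mathcal E}}
\newcommand{\U}{{\mathcal U}}
\newcommand{\p}{{\mathbb P}}
\newcommand{\map}{\dashrightarrow}
\newcommand{\eps}{\varepsilon}
\def\leq{\leqslant}
\def\geq{\geqslant}
\def\phi{\varphi}

\begin{document}

\begin{abstract}
A Cremona transformation of $\p^N$ is special if its base scheme is smooth and connected. We prove that, when it is defined by quadrics, either its base locus is a Severi variety, or its base locus is not secant defective and $N\leq16$. This completes the classification of special quadratic Cremona transformations for every $N$ other than $10$, $12$, $14$ and $16$.
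\end{abstract}
\title[Special quadratic Cremona transformations]{Special quadratic Cremona transformations and the lines on their base loci}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section*{Introduction}

This paper deals with the Cremona transformations of complex projective space that are defined by quadrics and are {\it special}, that is, have a smooth connected base scheme. We determine all those whose base locus is secant defective, and we show that the others exist only in dimension at most $16$.

Let $\phi:\p^N\map\p^N$ be such a transformation. It has {\it type} $(2,d)$ if its inverse is given by forms of degree $d$. If the base locus $X$ has dimension $n$ and secant defect $\delta$, then $N=2n+2-\delta$ and $n=d(\delta+1)-2$. Ein and Shepherd-Barron \cite{ESB} proved that $d=2$ exactly when $X$ is one of Zak's four Severi varieties. The base loci of dimension at most two were found by Crauder and Katz \cite{CK}. Those of dimension three were found by Staglian\`o \cite{St1,St2}, after an example of Hulek, Katz and Schreyer \cite{HKS}. The general restrictions known so far are due to Russo \cite[\S4]{Ru}. He settled the case of odd $N$, showed that $\delta=0$ for odd $d$, and noted that no example with $d\geq3$ and $\delta\geq2$ was known. Infinitely many pairs $(d,\delta)$ remained possible, both with $\delta=0$ and with $\delta>0$; see also the introduction of \cite{AS}.

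Theorem~\ref{defective} says that $\delta>0$ happens only for Severi varieties, and Theorem~\ref{nondefective} says that $\delta=0$ forces $d\leq9$. Thus the transformation of $\p^{26}$ attached to the Cayley plane is the only one with $N>16$. The resulting list, Corollary~\ref{list}, is complete for $N\neq10,12,14,16$. We do not decide whether there are examples in these four dimensions.

The proofs rest on the variety $\L_x$ of lines through a general point of a manifold cut out by quadrics. By a result of Ionescu and Russo \cite{IR2}, it is the base scheme of the second fundamental form. In our situation the map given by this form has small degree, so $\L_x$ must be large. On the other hand, a Chern class computation shows that the fibrations defined by lines have very small fibers (Lemma~\ref{chern}). Together these facts force the Picard group to be cyclic, see Theorem~\ref{dichotomy}.

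When $\delta>0$ we pass, following Russo, from $X$ to $\L_x$, and apply the above to a linear section of $\L_x$ with one apparent double point. When $\delta=0$ we apply it to $X$ itself. We then rule out a cyclic Picard group by studying the divisor of secant lines along which some quadric through $X$ is singular.

\section{Preliminaries}
\begin{enumerate}
\item[$(*)$] {\it Quadratic manifolds}
\end{enumerate}

We write $\p(U)$ for the space of lines in a complex vector space $U$, and use one letter for a point and for a vector representing it. The variety $X\subset\p^N=\p(U)$ is smooth, irreducible and non-degenerate, of dimension $n$ and codimension $c$. It is always {\it quadratic}, i.e.\ a scheme theoretic intersection of quadrics. We denote by $H$ the hyperplane class and by $SX$ the secant variety, and we put $\delta=2n+1-\dim SX$ and $k=c-n$. We call $X$ {\it prime of index} $i>0$ if $\Pic(X)=\mathbb ZH$ and $-K_X=iH$.

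Let $I=H^0(\I_X(2))$. We view each $P\in I$ as a symmetric bilinear form, and let $Q:U\times U\to I^*$ be the tautological map. For $x\in X$ put
\[T_x=\ker Q(x,\cdot),\qquad N_x=Q(x,U)\subset I^*,\qquad I_x=N_x^\perp\subset I.\]
Thus $\p(T_x)$ is the embedded tangent space, and $I_x$ consists of the quadrics singular at $x$. The $N_x$ form the bundle $\N=N_{X/\p^N}(-2)$, with $\det\N^*=(k-1)H-K_X$. It is a subbundle of $I^*\otimes\O$ and a quotient of $U\otimes\O(-1)$. So on every line $\ell\subset X$
\begin{equation}\label{split}
\N|_\ell=\O^{\,c-e}\oplus\O(-1)^{e},\qquad e=k-1-K_X\cdot\ell .
\end{equation}

An arc $x+st+s^2w+s^3w'+\cdots$ on the cone over $X$ satisfies $Q(t,t)=-2Q(x,w)$ and $Q(t,w)=-Q(x,w')$. Hence $Q(T_x,T_x)\subset N_x$. For $P\in I_x$ we may therefore define a bilinear form on $T_x\times N_x$ by $\sigma_P(t,Q(x,u))=P(t,u)$, and we have
\begin{equation}\label{syzygy}
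\sigma_P(t,Q(t,t))=0\qquad(t\in T_x).
\end{equation}

\begin{enumerate}
\item[$(**)$] {\it Lines and the tangential projection}
\end{enumerate}

Let $x\in X$ be general and put $r=n-1$. The lines of $X$ through $x$ form a smooth scheme $\L_x\subset\p(T_x/x)=\p^r$, of dimension $-K_X\cdot\ell-2$ at $\ell$. By \eqref{split}, if $\L_x\neq\emptyset$, then
\begin{equation}\label{gamma}
\Gamma_x=\{(\ell,y)\mid \ell\in\L_x,\ y\in\p(H^0(\ell,\N))\}\subset\L_x\times\p(N_x)
\end{equation}
has dimension $n-2$.

The tangential projection is $\pi_x(x')=Q(x,x')$. Its image $W_x\subset\p(N_x)$ has dimension $n-\delta$. The second fundamental form is the map $\psi_x(t)=Q(t,t)$ from $\p^r$ to $\p(N_x)$. By \cite[Theorem~2.4 and its proof]{IR2}, the base scheme of $\psi_x$ is $\L_x$, and the base scheme of $\pi_x$ is, away from $x$, the cone over $\L_x$.

After blowing up $x$, the base scheme of $\pi_x$ contains the strict transform of this cone and has the same trace on the exceptional divisor. So the two coincide, by Nakayama's lemma. Blowing up this smooth scheme we get a manifold $\widetilde X$, with exceptional divisors $E_x$ over $x$ and $G_x$ over the cone. On $\widetilde X$ the map $\pi_x$ is a morphism, given by $H'=H-2E_x-G_x$. The projection from $x$ is given by $h=H-E_x$.

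If $x'\neq x$ lies on $\ell\in\L_x$ and $w\in T_{x'}$, then $Q(x,w)=Q(x+\lambda x',w)$ for all $\lambda$, so $Q(x,w)\in H^0(\ell,\N)$. Therefore the two projections together send $G_x$ into $\Gamma_x$, and
\begin{equation}\label{contracted}
G_x\cdot h^{r-j}H'^j=0\qquad(0\leq j\leq r).
\end{equation}

The numbers $g_j=E_x\cdot h^{r-j}H'^j\leq2^j$ are the projective degrees of $\psi_x$. We put $\mu=\mu(X)=g_r$. By \cite[Proposition~4.4]{Ful},
\begin{equation}\label{mu}
\mu=2^r-\sum_Z\eps_r(Z),\qquad \eps_r(Z)=\int(1+2h)^r\,s(Z,\p^r),
\end{equation}
where $Z$ runs over the connected components of the base scheme. The same formula holds for any linear system of quadrics, and each $\eps_r(Z)$ is non-negative. The value of $\eps_r$ is $1$ for a point and $\binom{r+1}2+1$ for a plane. For a smooth curve $Z$ it is $(r-1)\deg Z+2\chi(\O_Z)$.

\begin{enumerate}
\item[$(*{*}*)$] {\it Special Cremona transformations}
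\end{enumerate}

Let $X$ be the base locus of a special Cremona transformation of type $(2,d)$. Let $B$ be the blow-up of $\p^N$ along $X$, with exceptional divisor $E=\p(\N)$, and let $q:B\to\p^N$ be the morphism given by $H'=2H-E$. We recall the following from \cite[\S2]{ESB} and \cite[\S4]{Ru}.
\begin{enumerate}
\item $X$ is non-degenerate, $\dim I=N+1$, and $H^j(\I_X(t))=0$ for $j,t\geq1$.
\item The exceptional divisor $E'$ of $q$ is irreducible, and $E'=dH'-H$. It is the strict transform of the hypersurface $SX$. Moreover $N=2n+2-\delta$ and $n=d(\delta+1)-2$.
\item $Y=q(E')$ has dimension $2(n-\delta)$. For general $y\in Y$, the fiber $\Pi_y=q^{-1}(y)$ is a linear space of dimension $\delta+1$, and $\Sigma_y=\Pi_y\cap E$ is a smooth quadric.
\end{enumerate}

Let $Y^0\subset Y$ be the open set where $\dim\Pi_y=\delta+1$. Its complement has codimension at least two, because $E'$ is irreducible. Since $-K_B\equiv(\delta+1)H$ on the fibers, \cite[Theorem~4.1]{AW} shows that $Y^0$ is smooth and that near $Y^0$ the map $q$ is its blow-up. So $\Pi_y$ is linear for every $y\in Y^0$, and $\Sigma_y$ is either a quadric or all of $\Pi_y$.

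Let $\Omega\subset X\times X$ be the open set where $Q(x,x')\neq0$. For $(x,x')\in\Omega$ the line $\langle x,x'\rangle$ is contracted to the point $Q(x,x')\in Y$. If $X$ is prime, the complement of $\Omega$ contains no divisor. Indeed, a divisor of type $(1,1)$ would make $Y$ a point, and one of type $(1,0)$ or $(0,1)$ would put $X$ inside a tangent space.

\section{Fibrations of quadratic manifolds by lines}

A {\it covering family} on a projective manifold is an irreducible component of its variety of lines whose members cover it. Any set of covering families has a rationally connected quotient, see \cite[IV.4.16]{Ko}. This map is defined and proper on an open set, so its general fiber is smooth with trivial normal bundle. If it is constant, we say that the families {\it connect} the manifold. Their classes then span $N_1$, see \cite[IV.3.13.3]{Ko}.

\begin{Lemma}\label{chern}
Let $F\subset X$ be a submanifold of dimension $f$ and codimension $b\geq1$, whose normal bundle is a successive extension of trivial line bundles. Let $M$ be a covering family on $F$, let $M_x$ be the set of its lines through a general $x\in F$, and put $a=\dim M_x$.
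\begin{enumerate}
\item If $b\geq2$, then $f\leq k+2$.
\item If $b=1$, then $a\geq f-k-2$. If equality holds, the space $\B_\ell=H^0(\ell,N^*_{F/\p^N}(1))$ of hyperplanes tangent to $F$ along $\ell$ has dimension $n$, and is constant on each component of $M_x$.
\end{enumerate}
\end{Lemma}

\begin{proof}
Let $\U$ be the tautological subbundle on $M$, and write $c(\U)^{-1}=\sum\omega_j$. The class $\omega_j$ is that of the lines meeting a linear space of codimension $j+1$. So $\omega_{f-1}$ is numerically $\deg(F)[M_x]$, and $\omega_j\omega_l$ is a non-zero effective class for $j\leq f-1$, $l\leq a$.

By \eqref{split}, the spaces $H^0(\ell,N^*_{X/\p^N}(1))$ form a bundle $\A$ of rank $e=k+1+a$ on $M$, and the corresponding $H^1$ vanish. The conormal sequence gives
\[0\to\A\to\B\to\mathcal C\to0,\]
where $\mathcal C$ is a successive extension of $b$ copies of $\U^*$. Hence
\[c(\A^*)=c(\B^*)\Big(\sum\omega_j\Big)^b.\]
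The part of degree $e+1$ vanishes. As $\B$ is a subbundle of $U^*\otimes\O$, each term on the right is a product of Chern classes of globally generated bundles. So each term of degree $e+1$ has degree zero in the Pl\"ucker embedding.

For $b\geq2$ this gives $f-1+a\leq e$, which is (1). For $b=1$ it gives $f-1\leq e$. In case of equality, $\B$ has rank $e+2=n$, and the term $c_1(\B^*)\omega_{f-1}$ shows that the map from $M_x$ to the Grassmannian defined by $\B$ is locally constant.
\end{proof}

\begin{Definition}
We call $X$ {\it admissible} if $H^j(\I_X(t))=0$ for $j,t\geq1$, and either $k=2$ and $\dim I=N+1$, or $k=1$, $\dim I\leq N+1$ and $X$ is rational.
\end{Definition}

\begin{Proposition}\label{curve}
Let $X$ be admissible, with $n\geq2k+4$. If the quotient by a set of covering families is not constant, its general fiber has dimension at most $k+2$.
\end{Proposition}

\begin{proof}
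By Lemma~\ref{chern} we need only exclude that the quotient is a morphism $\pi:X\to C$ onto a smooth curve. Let $F$ be its general fiber and $M$ a covering family on $F$. Then $f\geq2k+3$ and $a\geq f-k-2\geq k+1$.

We claim that $F$ is a complete intersection of $s\leq k+1$ quadrics in its span. Suppose first that $M$ does not connect $F$, and let $F'\subsetneq F$ be a general fiber of its quotient. Lemma~\ref{chern}~(1) gives $a+1\leq\dim F'\leq k+2$. So $F'$ is linear and equality holds in Lemma~\ref{chern}~(2). But the conormal sequence of $F'\subset F$ gives $c_1(\B^*)=(f-\dim F')\omega_1\neq0$ on the lines of $F'$ through $x$, a contradiction.

Thus $\Pic(F)=\mathbb ZH$, and $F$ is Fano of index $a+2\geq f-k$. If the inequality is strict, then $F$ is linear, a quadric, a cubic hypersurface or an intersection of two quadrics. This follows from the Kobayashi--Ochiai theorem and the classification of del Pezzo manifolds of dimension at least $7$, see \cite{Fuj}. A cubic is impossible, since $X$ would contain its span $\p^n$.

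If equality holds, $M_x$ is irreducible, because $2a\geq f-1$. Lemma~\ref{chern}~(2) then gives a rational map $x\mapsto\B_\ell$ ($\ell\in M_x$), which is constant on the general line of $M$. Such a line avoids the indeterminacy locus and $\Pic(F)=\mathbb ZH$, so the map is constant. Hence $F$ spans a $\p^{f+k+1}$, in which it is a component of an intersection of $k+1$ quadrics. Its curve section is an elliptic curve spanning $\p^3$, or a curve with $K=H$ spanning $\p^4$. So $\deg F\geq2^{k+1}$, and B\'ezout's theorem proves the claim.

Let $g$ be the genus of $C$. If $g=0$, the pencil $|F|$ and $n$ independent hyperplanes through $F$ give a $1$-generic $2\times n$ matrix of linear forms, of rank at most one on $X$. Its minors are independent, so $\binom n2\leq N+1=2n+k+1$. This is false for $n\geq2k+4$.

So $g\geq1$ and $k=2$. Let $\E=\pi_*\O(1)$, of rank $w=n+s$, and let $\mathcal R$ be the kernel of the generically surjective map $S^2\E\to\pi_*\O(2)$. It has rank $s$. Admissibility gives $\chi(\E)=2n+3$ and $\chi(\pi_*\O(2))=(2n+3)(n+1)$. By Riemann--Roch,
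\[\chi(\mathcal R)\geq\chi(S^2\E)-\chi(\pi_*\O(2))=s(2n+3)+\tbinom{w+1}2(g-1).\]
If $s\geq1$, the discriminant of the system of quadrics is a non-zero section of a positive rational multiple of $2s\det\E-w\det\mathcal R$. This yields $\chi(\mathcal R)\leq s\big(\frac2w(2n+3)+g-1\big)$, against the previous inequality.

Hence $s=0$ and $g=1$, and $X$ is the scroll of a bundle $\E$ of rank $n$ and degree $2n+3$. For a line bundle $L$ of degree $3$ we have $\chi(\E^*\otimes L)=n-3>0$. So $\pi$ has a section of degree at most $3$, which must be a plane cubic. Being quadratic, $X$ contains its plane, and a plane cannot dominate $C$.
\end{proof}

\begin{Theorem}\label{dichotomy}
Let $X$ be admissible, with $n\geq2k+4$. Assume that $X$ is not a prime manifold covered by lines.
\begin{enumerate}
\item If $k=2$, then $\mu>n(n+2)/2$.
\item If $k=1$, then $\mu>n$, except possibly when $n=6$, $\mu\in\{0,6\}$, and $3H\cdot C\leq-K_X\cdot C\leq4H\cdot C$ for every curve $C$ whose deformations cover $X$.
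\end{enumerate}
\end{Theorem}

\begin{proof}
We first arrange the components of $\L_x$ in $\rho$ groups, which may overlap. If the covering families, taken all together, do not connect $X$, we form a single group and put $\rho=1$.

Otherwise choose a minimal set $M_1,\dots,M_\rho$ connecting $X$, with classes $\ell_1,\dots,\ell_\rho$. By hypothesis $\rho\geq2$. Let $p_j$ be the quotient by all of these families except $M_j$, and let $A_j$ be the pull-back under $p_j$ of a very ample divisor. Then $A_j\cdot\ell_l=0$ for $l\neq j$, and hence $A_j\cdot\ell_j>0$. So the $\ell_j$ are a basis of $N_1(X)$, and every curve whose deformations cover $X$ is a non-negative combination of them.

Let $\ell=\sum u_j\ell_j$ be the class of any covering family. Its own quotient is not constant, so some non-zero effective divisor has degree zero on $\ell$. Therefore some $u_j$ vanishes, and $p_j$ contracts the family. The $j$-th group will consist of the components of $\L_x$ belonging to families contracted by $p_j$. It has at least $\rho-1$ members. The fibers grow each time one of the $M_j$ is added, so $\rho\leq k+3$ by Proposition~\ref{curve}.

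By the same proposition, in all cases each group lies in a $\p^{k+1}\subset\p^r$. It consists of connected components of an intersection of quadrics in that space. We now bound $\eps=\sum\eps_r(Z)=2^r-\mu$.

Let $k=2$, so $r\geq7$. If $\p^3$ or a quadric surface occurs in a group, the corresponding fiber $F$ is $\p^4$ or a four-dimensional quadric. Put $s=6$ or $s=5$ respectively, and $b=n-4\geq4$. The globally generated bundle $(I^*\otimes\O)/\N$ has on $F$ the Chern polynomial
\[\frac{(1-2t)^b}{(1-t)^{2b+s}}=\frac1{(1-t)^s}\Big(1-\frac{t^2}{(1-t)^2}\Big)^b.\]
The coefficients of $t^2$ and $t^4$ are $\binom{s+1}2-b$ and $\binom{s+3}4-b\binom{s+3}2+\binom b2$. The second is negative for $4\leq b\leq\binom{s+1}2$, and the first for larger $b$. So this case does not occur.

A group containing a plane has at most one other member, a point. Any other group consists of points, lines, conics, twisted cubics and elliptic quartics. Their values of $\eps_3$ are $1,4,6,8,8$, and their sum over the group is at most $8$. Such a group contributes at most $4r-4$ to $\eps$, and at most $2r+2$ if it has two or more members. Thus:
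\begin{itemize}
\item If $\rho\leq2$, then $\eps\leq r^2+r+4$.
\item If $\rho=3$, a plane must belong to one of the $M_j$. Any two of these families share a group, so there is at most one plane, and $\eps\leq\binom{r+1}2+1+3(2r+2)$.
\item If $\rho\geq4$, there is no plane, and $\eps\leq5(2r+2)$.
\end{itemize}
In each case $\mu\geq2^r-(r^2+r+24)>(r+1)(r+3)/2$, which proves (1).

Let $k=1$, so $r\geq5$. A group is a plane, a conic, a line with at most one point, or a set of at most four points. For $\rho\geq3$ we get $\eps\leq3(r+2)$, and for $\rho\leq2$ we get $\eps\leq r^2+r+2$. So $\mu>r+1$, unless $r=5$ and $\eps\geq26$. In that case $\rho=2$, and the groups are two planes, or a plane and a conic. Then $\mu\in\{0,6\}$ and $-K_X\cdot\ell_j\in\{3,4\}$, which proves (2).
\end{proof}

\section{Quadratic manifolds with one apparent double point}

The manifolds of this section have one apparent double point in the sense of \cite{CMR}.

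\begin{Definition}
A quadratic manifold $V\subset\p^{2v+1}$ of dimension $v$ is {\it of class} $(v,d)$ if some linear system of quadrics with base scheme $V$ maps $\p^{2v+1}$ onto a normal hypersurface $W\subset\p^{2v+1}$ of degree $d\geq1$, the general fiber being one secant line of $V$.
\end{Definition}

\begin{Proposition}\label{oadp}
Let $V$ be of class $(v,d)$.
\begin{enumerate}
\item $V$ is admissible, and $\dim I=2v+2$ if $d\geq2$.
\item $\deg V=2+g_0+\dots+g_{v-1}$ and $\mu=v+1-d$.
\item If $v\geq6$, then $V$ is prime and covered by lines, and its index $i$ satisfies
\[(2\mu+1)(2i-v+1)=v+3.\]
\end{enumerate}
\end{Proposition}

\begin{proof}
Since $W$ is normal and the fibers are connected, $I=H^0(\O_W(1))$. A general point $Q(x,x')$ of $W$ determines $\{x,x'\}$, so $\pi_x:\widetilde V\to\p(N_x)=\p^v$ is birational. Finally, by \cite{BEL} a quadratic manifold satisfies $H^j(\I(t))=0$ for $j\geq1$ and $t\geq2c-N$. Here $2c-N=1$, and (1) follows.

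On $\widetilde V$ we have $h-H'=E_x+G_x$, $h^v=\deg V-1$ and $H'^v=1$. So the formula for the degree follows from \eqref{contracted}.

To compute $\mu$, consider the map $\eta:\p(\N)\to W$, which has degree two. Via $(x,x')\mapsto(x,Q(x,x'))$, the space $\p(\N)$ is birational to the blow-up of $V\times V$ along the diagonal. The involution of $\eta$ becomes the exchange of factors.

Let $S\subset\p(\N)$ be a prime divisor dominating $V$. As $\pi_x$ is a birational morphism contracting $G_x$, it corresponds to a prime divisor $S'$ of that blow-up. The lines parametrized by $S'$ sweep out a hypersurface of $\p^{2v+1}$. Indeed, if $S'$ is the exceptional divisor, then $\psi_x$ is generically finite, so the tangent variety has dimension $2v$. Otherwise $\pi_x$ is \'etale at $x'$ for general $(x,x')\in S'$. Then $T_x\oplus T_{x'}=U$, so the sum map on the product of the affine cones is \'etale there.

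On the blow-up of $\p^{2v+1}$ along $V$, a prime divisor either dominates $W$ or is linearly equivalent to a positive multiple of the pull-back of $\O_W(1)$. Its image thus has codimension at most one. We conclude that $\eta(S)$ is a divisor of $W$.

Therefore a general $\p(N_x)$ meets the singular locus of $W$ in codimension at least two. Moreover $\eta$ ramifies along $S$ exactly when the involution fixes $S'$ pointwise, that is when $S'$ is exceptional, and the ramification is then simple. So the ramification divisor cuts on $\p(N_x)$ a divisor of degree $\mu$. Since $K_{\p(\N)}=\eta^*\O(-v-1)$ and $K_W=\O(d-2v-2)$, we get $\mu=v+1-d$.

For (3), let $C$ be the preimage of a general line under $\pi_x$. It misses $G_x$, and $E_x\cdot C=\mu$, $-K_{\widetilde V}\cdot C=v+1$. Hence
\[H\cdot C=2\mu+1,\qquad -K_V\cdot C=(v-1)\mu+v+1.\]
For $v=6$ and $\mu\in\{0,6\}$ the ratio of these numbers is $7$ or $37/13$, so the exception in Theorem~\ref{dichotomy} does not occur. As $\mu\leq v$, that theorem shows that $V$ is prime and covered by lines. The last formula is $-K_V\cdot C=iH\cdot C$.
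\end{proof}

\begin{Proposition}\label{small}
There is no manifold of class $(6,1)$, $(4,4)$ or $(7,6)$.
\end{Proposition}

\begin{proof}
In class $(6,1)$ we have $\mu=6$, and $13$ does not divide $9$.

In class $(4,4)$ we have $\mu=1$, so $\deg V\leq2+1+2+4+1=10$. By admissibility and Kodaira vanishing, $V$ is arithmetically Cohen--Macaulay. It therefore lies on as many quadrics as its section by a general $\p^5$, that is on at least $21-10=11$. But $\dim I=10$.

In class $(7,6)$ we have $\mu=2$ and $i=4$. By Serre duality and Kodaira vanishing,
\[\chi(\O_V(s-2))=s(s^2-1)(\alpha s^4+\beta s^2+\gamma).\]
The values at $s=2,3,4$ are $1,16,120$. This gives $\alpha=19/2520$, so $\deg V=38$.

Now $\L_x\subset\p^6$ is a smooth, possibly disconnected, surface. Let $Z$ be a general hyperplane section, $e=\deg Z$ and $\chi=\chi(\O_Z)$. The projective degrees of $\psi_x$ are
\[1,\ 2,\ 4,\ 8,\ 16-e,\ 32-4e-2\chi,\ 2.\]
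Their sum is $36$, so $5e+2\chi=29$. The Hodge inequality $g_4^2\geq g_3g_5$ gives $e\leq7$, and clearly $\chi\leq e$. So $(e,\chi)$ is $(7,-3)$ or $(5,2)$.

In the first case $Z$ has a component of genus at least $4$. By Castelnuovo's bound it lies in a $\p^3$, where it cannot be a component of an intersection of quadrics.

In the second case $\L_x$ is disconnected. If a component spanned more than a $\p^3$, its secant variety would have dimension at least $4$ and would meet another component. The resulting trisecant line would lie in $\L_x$ and join the two. So all components are planes or quadrics. As $e=5$, there are at least three of them and $\chi\geq3$, a contradiction.
\end{proof}

\section{Special Cremona transformations; the classification}

From now on $X$ is as in $(*{*}*)$. We need two results on the case where $X$ is prime.

\begin{Proposition}\label{normal}
Assume that $X$ is prime, $\delta\geq2$ and $d\geq3$. Put $m=n-\delta$. Then $\L_x$ is irreducible, and its section by a general $\p^{m+1}$ is of class $(m/2,d)$.
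\end{Proposition}

\begin{proof}
The morphism $q|_E$ is birational onto its image, and $E$ has Picard number two. So $q|_E$ contracts at most one prime divisor, and $\mathcal W=E\cap E'$ is irreducible. It is generically reduced and is dominated by $X\times X$. Its fiber over a general $x\in X$ is therefore $W_x$, which is thus a hypersurface of degree $d$ in $\p(N_x)=\p^{m+1}$.

The fiber of $\psi_x$ over a general $y\in W_x$ is the $\p^{\delta-1}$ of tangent directions to $\Sigma_y$ at $x$. It meets $\L_x$ in a smooth quadric. By \cite[Theorem~2.1]{Ru}, the conics of $\Sigma_y$ have anticanonical degree $n+\delta$ in $X$. So $\L_x$ has pure dimension $\frac{n+\delta}2-2$.

Two distinct components $Z_1,Z_2$ of $\L_x$ are disjoint, which forces $\delta=2$. The number of lines through a general point that meet both is then $\deg Z_1\deg Z_2$. These lines are fibers of $\psi_x$, so $Z_1$ and $Z_2$ are linear. It follows that $W_x$ is a birational image of $Z_1\times Z_2$ under a base point free system of type $(1,1)$. This gives $d=\binom m{m/2}\geq m=3d-4$, which is false. So $\L_x$ is irreducible, and it remains to prove that $W_x$ is normal.

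Let $Y_1\subset Y^0$ be a prime divisor and let $y\in Y_1$ be general. As $\mathcal W$ is irreducible, $\Sigma_y\neq\Pi_y$. Suppose that $\Sigma_y$ is a double hyperplane $2\Lambda$. Then $E$ is tangent to $q^{-1}(Y_1)$ along $\Lambda$. The differential of the equation of $E$ is a nowhere vanishing section of $N^*_{q^{-1}(Y_1)/B}(E)|_\Lambda=\O(2)\oplus\O(3)$, which is impossible for $\delta\geq2$. Hence $\Sigma_y$ is a reduced quadric, and some divisor of $\Omega$ dominates $Y_1$.

We claim that every prime divisor $D\subset X\times X$ has an image of codimension at most one in $Y$. Suppose that $D$ does not dominate $Y$, and let $s$ be its equation, of type $(j,j')$. For general $y$, the restriction of $s$ to $\Sigma_y\times\Sigma_y$ vanishes only where $Q(x,x')=0$. This divisor has type $(1,1)$. It is irreducible for $\delta\geq3$, and for $\delta=2$ it has two components with independent classes. So $j=j'$, and for general $P\in I$ the function $s/P(x,x')^j$ comes from a non-constant rational function on $Y$. The latter vanishes along some prime divisor $Y_1\subset Y^0$. A divisor of $\Omega$ dominating $Y_1$ must be $D$, and the claim follows.

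Suppose now that $W_x$ is singular along a divisor for general $x$. Both $E_x$ and $G_x$ dominate $W_x$, so that divisor is the image of a divisor of $X$. Letting $x$ vary, we find a prime divisor $D\subset X\times X$, dominating the first factor, such that $W_x$ is singular at $y=Q(x,x')$ for general $(x,x')\in D$. By the claim, $y\in Y^0$. Since $Q(x,x')\neq0$, the quadric $\Sigma_y$ is smooth at $x$. So $\mathcal W$ is smooth at $(x,y)$, and by generic smoothness $W_x$ is smooth at $y$, a contradiction.
\end{proof}

\begin{Proposition}\label{prime}
If $\delta=0$, then $X$ is not a prime manifold covered by lines.
\end{Proposition}

\begin{proof}
Assume the contrary, and let $i$ be the index. Here $\dim I=2n+3$, $\dim N_x=n+2$, $\dim I_x=n+1$ and $\det\N^*=(i+1)H$. Put
\[\kappa(x,x')=\dim(I_x\cap I_{x'})=\dim(N_x\cap N_{x'})-1,\qquad\theta=n-1-2i.\]

\smallskip
{\it Step 1. The lines over $Y^0$.} Let $Y^{00}\subset Y^0$ be the open set where the line $\Pi_y$ is not contained in $E$. Suppose that its complement contains a divisor. The preimage of this divisor is a divisor $\Theta$ of $E$, contracted by $q|_E$. If $\Theta$ dominates $X$, its general fiber has dimension $n$ and lies in the image of $\Gamma_x$, against \eqref{gamma}. Otherwise $\Theta$ is the preimage of a divisor of $X$, hence nef, against the negativity lemma. So $Y\setminus Y^{00}$ has codimension at least two.

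Along a fiber of a smooth blow-up, the images of the differential span the tangent space of the target. Hence, for $y\in Y^{00}$, no non-zero $P\in I$ is singular along $\Pi_y$.

\smallskip
{\it Step 2. The divisor $\kappa>0$.} On $\Omega$ consider the sum map
\[\alpha:I_x\oplus I_{x'}\to Q(x,x')^\perp\]
between bundles of rank $2n+2$. Its corank is $\kappa$, which vanishes over $Y^0$ by Step~1. So $\det\alpha$ defines a divisor $D$ of type $(i,i)$ on $X\times X$.

On the Hilbert square $X^{[2]}$, let $2\xi$ be the class of the divisor of non-reduced schemes. The forms $P(x,x')$ are sections of $H-2\xi$. The map $j:Y^{00}\to X^{[2]}$, $y\mapsto\Sigma_y$, is injective, and $j^*(H-2\xi)=\O(1)$. Write the divisor induced by $D$ on $X^{[2]}$ as $\sum m_lD_l$, where $D_l$ is prime of class $a_l(H-2\xi)-\tau_l\xi$, with $a_l>0$. We have $j^*D_l=0$, so $\O(a_l)=\tau_l\,j^*\xi$. Intersecting with a general complete curve in $Y^{00}$, we get $\tau_l\geq1$ and $j^*\xi\neq0$. In particular the general tangent line lies over $Y^{00}$.

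Blow up the diagonal of $X\times X$. The map $Q(x,x')$ vanishes to order two on the exceptional divisor. At a general point $(x,t)$ of this divisor, $\alpha$ extends to a map onto $I_x\subset Q(t,t)^\perp$, of corank $n+1$. Its normal derivative, from the kernel to the cokernel, is $P\mapsto\pm\sigma_P(t,\cdot)$. This is injective, since no $P\neq0$ is singular along $\langle x,t\rangle$. So the determinant of the extension vanishes to order $n+1$, and $D$ has multiplicity $n-1$ along the diagonal. Therefore
\[\theta=\sum m_l\tau_l.\]

Fix a component $D'\subset X\times X$ lying over $D_1$, and let $\kappa\geq1$ be the general corank on it. Then
\begin{equation}\label{upper}
\kappa\leq m_1\leq\theta .
\end{equation}
As $\tau_1>0$, the divisor $D'$ contains the diagonal, so it dominates both factors.

\smallskip
{\it Step 3. A contracted curve.} The image of $D'\cap\Omega$ lies in $Y\setminus Y^0$, which has dimension at most $2n-2$. So through a general point of $D'$ there is a curve in $D'$, smooth at that point, along which $Q(x,x')$ is proportional to a fixed vector $y$. Let $C$ be the normalization of its closure, and let $\nu$ be the degree of $\O(1,1)$ on $C$.

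The spaces $I_x\cap I_{x'}$ define a rank $\kappa$ subbundle of $I\otimes\O_C$, of degree $-p\leq0$. Its annihilator is the saturation of the image of $N_x\oplus N_{x'}\to I^*\otimes\O_C$. The kernel of this map has degree at most zero. So the length $T$ of the torsion of its cokernel satisfies
\begin{equation}\label{torsion}
T\leq(i+1)\nu-p.
\end{equation}

We bound $T$ from below at a point of $C$, with local ring $R$ and parameter $s$. Write $x'=x+s^et$, where $e\geq0$ and $x,t$ are independent modulo $s$. Then $Q(x,t)=-\frac12s^eQ(t,t)$ and $Q(x,x')=-\frac12s^{2e}Q(t,t)$. Let $b$ be the order of $Q(t,t)$. Summing over the points of $C$, we get $\nu=\sum(2e+b)$.

The cokernel in question is that of $N_{x'}\to(I^*\otimes R)/N_x$. This map equals $s^e\gamma$, where $\gamma(Q(x',u))$ is the class of $Q(t,u)$. The kernel of $\gamma$ has rank $\kappa+1$.

Over $R/s^b$ the line $\ell=\langle x,t\rangle$ lies in $X$. If $b>0$, then by \eqref{split} and base change $H^0(\ell,\N)$ is a free summand of $N_{x'}/s^b$, of rank $n+1-i$. Any of its elements can be written as $Q(x+\lambda t,u(\lambda))$, where $u$ is a polynomial in $\lambda$ and the value does not depend on $\lambda$. Hence
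\[Q(t,u(\lambda))=-Q\big(x,(u(\lambda)-u(0))/\lambda\big).\]
Putting $\lambda=s^e$, we see that $\gamma$ kills this summand modulo $s^b$. By the theory of elementary divisors, the local length of the torsion is at least $(n+1-\kappa)e+(n-i-\kappa)b$.

Comparing with \eqref{torsion} we obtain
\[p+(\theta-\kappa)\sum(e+b)\leq0 .\]
Since $\nu>0$, \eqref{upper} gives $\kappa=m_1$ and $p=0$. Thus $J=I_x\cap I_{x'}$ is constant along $C$.

\smallskip
{\it Step 4. A conic through $x$ and $x'$.} Let $(x,x')$ be our general point of $D'$, and put $M=N_x\cap N_{x'}$. The kernel of $\alpha$ is $J$ and its cokernel is $(M/y)^*$. Choose $t\in T_x$ such that the direction $(t,0)$ is transversal to $D'$. The derivative of $\alpha$ in this direction is $P\mapsto\pm\sigma_P(t,\cdot)|_M$. It is an isomorphism, because $m_1=\kappa$. So:
\begin{equation}\label{radical}
\text{if $z\in M$ and $\sigma_P(t,z)=0$ for all $P\in J$, then $z\in\langle y\rangle$.}
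\end{equation}

Let $(w,w')\in T_x\times T_{x'}$ represent a non-zero tangent vector to $C$. Since $J$ is constant, $w$ and $w'$ lie in the kernel of every $P\in J$. Since $y$ is constant, $Q(w,x')+Q(x,w')\in\langle y\rangle$. So $Q(x,w')\in M$, and $\sigma_P(t,Q(x,w'))=P(t,w')=0$. By \eqref{radical}, both $Q(x,w')$ and $Q(w,x')$ are multiples of $y$. Subtracting multiples of $x'$ and $x$ from $w'$ and $w$, we may assume that they vanish.

One of $w,w'$ is non-zero; call it $u$. It lies in $T_x\cap T_{x'}$, hence not in $\langle x,x'\rangle$, and $Q(u,u)\in M$. Polarizing \eqref{syzygy} gives
\[\sigma_P(t,Q(u,u))=-2\sigma_P(u,Q(t,u))=0\qquad(P\in J).\]
So $Q(u,u)\in\langle y\rangle$ by \eqref{radical}. The plane $\langle x,x',u\rangle$ therefore meets $X$ in a conic through $x$ and $x'$. This conic is smooth, or consists of a line through $x$ and a line through $x'$.

Each of $x$, $x'$ is a general point of $X$, so these rational curves are free. The pairs of points on free smooth conics depend on at most $(2i+n-3)+2$ parameters. The pairs joined by two free lines depend on at most $n+2(i-1)$. But $2i+n-1=2n-2-\theta<\dim D'$, a contradiction.
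\end{proof}

We can now prove the two theorems announced in the Introduction.

\begin{Theorem}\label{defective}
If the base locus $X$ of a special Cremona transformation of type $(2,d)$ is secant defective, then $d=2$ and $X$ is a Severi variety.
\end{Theorem}

\begin{proof}
By \cite[Theorem~2.6]{ESB} it is enough to exclude $d\geq3$. The manifold $X$ is linearly normal and conic-connected. By the classification in \cite{IR1}, it is prime, or else it is one of the following: a quadratic Veronese variety, its projection from the span of a smaller one, a Segre product of two projective spaces, or a hyperplane section of such a product. In this list $SX$ is a hypersurface only for the Veronese surface, $\p^2\times\p^2$ and its hyperplane section. None of them has $n=d(\delta+1)-2$ with $d\geq3$.

So $X$ is prime, of index $\frac{n+\delta}2$ by \cite[Theorem~2.1]{Ru}. Hence $m=n-\delta=(d-1)(\delta+1)-1$ is even, and so are $d$ and $\delta$. Proposition~\ref{normal} gives a linear section $V$ of $\L_x$ of class $(v,d)$, with $v=m/2$. If $(d,\delta)=(4,2)$, the class is $(4,4)$, which Proposition~\ref{small} excludes.

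Otherwise $v\geq7$. For $\mu=\mu(V)=v+1-d$ we have
\[2\mu+1=(d-1)(\delta-1),\qquad 2(v+3)=(d-1)(\delta+1)+5.\]
By Proposition~\ref{oadp}~(3), $d-1$ divides $5$. So $d=6$ and $2(\delta-1)$ divides $\delta+2$, that is $\delta=2$ or $\delta=4$. For $\delta=2$ the class of $V$ is $(7,6)$, again excluded.

For $\delta=4$, the quadratic manifold $X_1=\L_x\subset\p^{27}$ has dimension $14$. Since $V$ is prime of index $6$, the Lefschetz theorem shows that $X_1$ is prime of index $8$. The general fiber of the map $\psi_x$ is a $\p^3$ meeting $X_1$ in a smooth quadric surface. Hence the second fundamental form of $X_1$ at a general point is a dominant map $\p^{13}\map\p^{12}$, whose general fiber is one secant line of its base scheme $X_2$. This scheme is smooth of pure dimension $6$. It is irreducible by the argument used for $\L_x$ in Proposition~\ref{normal}, because $\binom{12}6\neq1$. So $X_2$ is of class $(6,1)$, against Proposition~\ref{small}.
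\end{proof}

\begin{Theorem}\label{nondefective}
If the base locus $X$ of a special Cremona transformation of type $(2,d)$ is not secant defective, then $n\leq7$. Equivalently, $d\leq9$ and $N\leq16$.
\end{Theorem}

\begin{proof}
Here $N=2n+2$, $d=n+2$, and $X$ is admissible with $k=2$. If $n\geq8$, Theorem~\ref{dichotomy} and Proposition~\ref{prime} give $\mu>n(n+2)/2$. We show that this is impossible.

The map $\pi_x$ is birational onto $W_x$, which is a component of the hypersurface $E'\cap\p(N_x)\subset\p^{n+1}$ of degree $n+2$. For $y\in\p(N_x)$, the forms $\sigma_P(\cdot,y)$ define a map $\sigma(y):T_x/x\to I_x^*$. It is given by an $(n+1)\times n$ matrix of linear forms, and it is the differential of $q|_E$ in the directions normal to $\p(N_x)$. So it is injective outside $E'$. It is also injective at a general $y\in W_x$, since there the line $\Pi_y$ is transversal to $E$.

As $\mu>0$, the image $Z$ of $\psi_x$ has codimension two in $\p^{n+1}$. By \eqref{syzygy} it lies in the degeneracy locus of $\sigma$. There are three cases.

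Suppose that $\dim\ker\sigma(y)\geq2$ along $Z$. A maximal minor of $\sigma$ not vanishing on $W_x$ shows that $nH'-2E_x$ is effective on $\widetilde X$. Intersecting with $H'^{n-1}$ we get $2\mu\leq n(n+2)$.

Suppose that $Z$ lies in a hypersurface $W'$ contained in the degeneracy locus. Then $W'\neq W_x$ and $\deg W_x+\deg W'\leq n+2$. The equation of $W'$ gives in the same way $\mu\leq\deg W_x\deg W'\leq(n+2)^2/4$.

In the remaining case, the graph of $\psi_x$ is an irreducible component of the scheme $\sigma(y)t=0$ in $\p^{n-1}\times\p^{n+1}$. This scheme is cut out by $n+1$ divisors of type $(1,1)$. B\'ezout's theorem \cite[\S12.2]{Ful} gives $\mu\leq\binom{n+1}2$.

In every case $\mu\leq n(n+2)/2$.
\end{proof}

Combining the two theorems with the classification for $n\leq3$ in \cite{CK,St1}, and with the examples in \cite{CK,HKS,St2}, we obtain:

\begin{Corollary}\label{list}
Let $N\neq10,12,14,16$. The base locus of a special quadratic Cremona transformation of $\p^N$ is one of the following, and each case occurs:
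\begin{enumerate}
\item[(a)] type $(2,2)$: the Veronese surface in $\p^5$, $\p^2\times\p^2\subset\p^8$, $\mathbb G(1,5)\subset\p^{14}$, or the Cayley plane in $\p^{26}$;
\item[(b)] type $(2,3)$: an elliptic quintic curve in $\p^4$;
\item[(c)] type $(2,4)$: a septic elliptic scroll, or the plane blown up at eight points and embedded with degree $8$, in $\p^6$;
\item[(d)] type $(2,5)$: a scroll of degree $12$ over a rational surface, or a Fano threefold blown up at a point and embedded with degree $13$, in $\p^8$.
\end{enumerate}
\end{Corollary}

\begin{Remarks}
\begin{enumerate}
\item Any further example has type $(2,d)$ with $6\leq d\leq9$, and its base locus is a manifold of dimension $d-2$ in $\p^{2d-2}$. By Proposition~\ref{prime} it is not a prime manifold covered by lines. The existence of such examples is left open.
\item The bound in Lemma~\ref{chern}~(1) is attained by the fibers $\p^f$ of the Segre variety $\p^f\times\p^2$, for which $k=f-2$.
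\item Connectedness of the base scheme cannot be dropped. For every $N\geq3$, the quadrics through a smooth quadric of codimension two and a point outside its span define a Cremona transformation of $\p^N$.
\end{enumerate}
\end{Remarks}

\end{document}
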